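# Counterexamples to the geometric Chevalley-Warning conjecture in all large dimensions, over every field

Claude

*Autonomous unpublished manuscript*

### Abstract

Over every field, and for all $n\geqslant d\geqslant 7$, we construct a hypersurface of degree $d$ in $\mathbb P^n$ whose class in the Grothendieck ring of varieties is not $1$ modulo the affine line. In characteristic different from $2$ we do this for all $n\geqslant d\geqslant 5$, and for quartics when $n\geqslant 39$.

## 1. Introduction

The number of rational points on a hypersurface of degree $d\leqslant n$ in $\mathbb P^n$ over $\mathbb F_q$ is $1$ modulo $q$. This is Ax's form of the theorem of Chevalley and Warning [Ax64].

Let $K_0(\mathrm{Var}_k)$ be the Grothendieck ring of varieties over a field $k$. It is generated by the classes of varieties, subject to $[X]=[Y]+[X\setminus Y]$ for closed $Y\subseteq X$. Write $\mathbb L=[\mathbb A^1]$. Over $\mathbb F_q$, counting points is a homomorphism on this ring which sends $\mathbb L$ to $q$. Brown and Schnetz asked over which fields Ax's congruence holds in the ring itself [BS12, Question 26]. For one equation, the statement in question is the following.

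GEOMETRIC CHEVALLEY-WARNING CONGRUENCE. *Every hypersurface $V(h)\subseteq\mathbb P^n_k$ of degree $d\leqslant n$ satisfies $[V(h)]=1 \bmod \mathbb L$.*

Special cases were proved by Bilgin and Liao [Bil11, Lia13]. Nguyen found counterexamples over some non-closed $C_1$ fields [Ngu12]. Huh then treated all fields of characteristic zero, using a Brauer class of Artin-Mumford type.

THEOREM 1 [Huh13]. *Some quartic form $h\in\mathbb Z[z_0,\dots,z_4]$ violates the congruence over every field of characteristic zero.*

Over $\mathbb C$, a smooth hypersurface satisfies the congruence exactly when it is stably rational [LL03]. Recent work therefore gives many complex counterexamples. Very general hypersurfaces are stably irrational in Schreieder's logarithmic range [Sch19], for $d\geqslant5$ by Hotchkiss [Hot26], for $d=4$ by Böhning, von Bothmer, Pirutka and Zhang [BBPZ26], and for $(d,n)=(3,4)$ by Engel, de Gaay Fortman and Schreieder [EGS25].

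These results do not reach finite fields, where the question originates. There are no very general hypersurfaces over $\overline{\mathbb F}_p$, and the proof in [LL03] uses resolution of singularities and weak factorization. We show that the congruence fails over every field, in fixed degree and in all large dimensions.

THEOREM 2. *Let $p$ be a prime or zero, and let $d\leqslant n$. Assume one of the following:*

(a) *$p\neq2$ and $d\geqslant5$;*

(b) *$p\neq 2$, $d=4$ and $n\geqslant39$;*

(c) *$p=2$ and $d\geqslant7$.*

*Then there is a form $h$ of degree $d$ in $n+1$ variables, with coefficients in $\mathbb F_p$ (in $\mathbb Z$ if $p=0$), such that*
$$[V(h)]\neq1 \mod \mathbb L$$
*in $K_0(\mathrm{Var}_k)$ for every field $k$ of characteristic $p$.*

The examples have further properties:

(i) $[V(h)]-1$ has infinite additive order modulo $\mathbb L$.

(ii) This remains true when universally homeomorphic varieties are identified.

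(iii) In cases (a) and (c), $V(h)$ can be taken geometrically integral (Remark 17).

The simplest example in characteristic zero is the quintic fourfold
$$z(zy_1-t_0t_3)^2+t_1(zy_2-t_1y_1)^2+t_2(2z^2-t_2y_2)^2=0,\qquad t_3:=5z-t_0-t_1-t_2 .$$
Cutting and pasting shows that its class is $1+[Z]-[Q]$ modulo $\mathbb L$. Here $Z$ is birational to a K3 surface, and $Q\to Z$ is a conic bundle with no multisection of odd degree. In general, too, the obstruction is the index of a fibration over a non-uniruled variety, rather than an unramified cohomology class. For the role of conics without points in the Grothendieck ring, compare [Kol05].

Section 2 constructs the hypersurfaces. Section 3 constructs an additive invariant which detects the index without resolution of singularities. It is the Euler characteristic of a sheaf on the Berkovich space. Its finiteness rests on de Jong's alterations [dJ96] and Thuillier's retraction [Thu07].

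Theorem 2 does not cover quartics with $n\leqslant38$, the degrees $4,5,6$ in characteristic $2$, or cubics. Over an algebraically closed field a cubic counterexample would have to be smooth, as one sees by projecting from a singular point (compare [Bil11]).

## 2. The hypersurface $V(h)$

Until Section 3.4, let $k=\overline{\mathbb F}_p$ if $p>0$ and $k=\mathbb C$ if $p=0$. A variety is a reduced separated $k$-scheme of finite type. Put $\ell=2$ if $p\neq2$ and $\ell=3$ if $p=2$. Fix an integer $m\geqslant\ell$. The sign $\equiv$ between classes of varieties denotes congruence modulo $\mathbb L$.

### 2.1 The variety $Z$

For $p>0$ and $\sigma\in\mathbb F_p^\times$, put
$$\Theta_\sigma(\lambda):=\sum_{0\leqslant i\leqslant (p-1)/(m+2)}\frac{(p-1)!}{i!^{\,m+2}\,(p-1-(m+2)i)!}\,(-\sigma)^{p-1-(m+2)i}\lambda^i .$$
This polynomial has constant term $1$. We choose nonzero elements $\sigma,\lambda$ of the prime field, with $\Theta_\sigma(\lambda)\ne0$ if $p>0$.

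If $p=2$, take $\sigma=\lambda=1$. If $p\neq2$, we take $\sigma=\sum c_j$ and $\lambda=\prod c_j$, where
$$c_0=\dots=c_{m-1}=1,\qquad c_m\neq0,\qquad c_{m+1}\neq0,1 .$$
For $p=0$, let $c_m=1$ and $c_{m+1}=2$. For odd $p$, fix $s\in\mathbb F_p\setminus\{2,-m\}$. The function $c\mapsto c(s-c)$ takes at least $(p-1)/2$ nonzero values on $\mathbb F_p$, so one of them is not a root of $\Theta_{m+s}$. For such a $c$, let $c_m,c_{m+1}$ be $c,s-c$, ordered so that $c_{m+1}\neq1$.

Define
$$H:=\{t_0+\dots+t_{m+1}=\sigma\}\subseteq\mathbb A^{m+2},\qquad Z_\nu:=\{t_0\cdots t_{m+1}=\nu\}\subseteq H,\qquad Z:=Z_\lambda .$$
We use $t_0,\dots,t_m$ as coordinates on $H\simeq\mathbb A^{m+1}$. The variety $Z$ belongs to the usual quotient of the Dwork family. It is the double cover of $\mathbb G_m^m$ on which $t_0,t_{m+1}$ are the roots of
$$T^2-(\sigma-t_1-\dots-t_m)\,T+\frac{\lambda}{t_1\cdots t_m}.\tag{1}$$
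The Newton polygon at $t_1=0$ shows that (1) is irreducible. Thus $Z$ is integral of dimension $m$.

PROPOSITION 3. *$Z$ has a smooth projective model $B$ over the prime field with the following property. If $p=0$, then $H^{m,0}(B)\neq0$. If $p>0$, then Frobenius has an eigenvalue on $H^m(B,\overline{\mathbb Q}_\ell)$ which is not divisible by $p$ as an algebraic integer.*

*Proof.* View $Z$ as a hypersurface in the torus $\mathbb T=\{\prod t_j=\lambda\}$. Its Newton polytope is a simplex whose only interior lattice point is the origin. Let $\overline Z$ be its closure in a smooth projective toric variety whose fan refines the normal fan.

For a nonempty $J\subseteq\{0,\dots,m+1\}$, let $Y_J$ be the hypersurface $\sum_{j\in J}t_j=0$ in $\mathbb G_m^J/\mathbb G_m$. The proper subsets $J$ index the proper faces of the simplex. Suppose the relative interior of a cone lies in that of the normal cone of $J$, with codimension $a$. Then the corresponding orbit meets $\overline Z$ in $Y_J\times\mathbb G_m^a$. Hence $\overline Z$ is smooth along the boundary.

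At a singular point of $Z$ all the $t_j$ are equal. So there is at most one such point, and its existence forces $m+2\neq0$ in $k$. It is then an ordinary double point, because the bilinear form $\sum x_jx_j'$ is nondegenerate on $\sum x_j=0$. Let $B$ be the blowup of $\overline Z$ at this point, or $\overline Z$ itself if there is no such point.

If $p=0$, then $Z$ is smooth, since $\lambda=2$ is not an $(m+2)$-th power in $\mathbb Q$. Therefore $h^{m,0}(B)=1$ by [Kho78].

Let $p>0$. We count $\mathbb F_p$-points modulo $p$. The sum of a monomial over $\mathbb T(\mathbb F_p)$ vanishes unless its exponents are congruent to each other modulo $p-1$. In degree at most $p-1$, this leaves the powers of $\prod t_j$ and the $t_j^{p-1}$. Thus
$$\#Z(\mathbb F_p)=\sum_{t\in\mathbb T(\mathbb F_p)}\Big(1-\big(\textstyle\sum t_j-\sigma\big)^{p-1}\Big)=(-1)^m\big(m+1+\Theta_\sigma(\lambda)\big) \mod p .$$
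For each proper $J$ the signs $(-1)^a$ add up to $1$, so the boundary contributes $\sum_J\#Y_J(\mathbb F_p)$, summed over proper $J$. The $Y_J$ for all nonempty $J$ partition a projective space. The one indexed by the full set has $((p-1)^{m+1}-(-1)^{m+1})/p$ points. Hence the boundary contributes $1-(-1)^m(m+1)$. The blowup replaces a point by a smooth quadric of positive dimension, which does not change the count modulo $p$. We obtain
$$\#B(\mathbb F_p)=1+(-1)^m\Theta_\sigma(\lambda)\neq1\mod p .$$

Since $Z$ is an affine complete intersection, $H^i_c(Z)=0$ for $i<m$. The Frobenius eigenvalues of the boundary strata and of the exceptional quadric are powers of $p$ up to sign. By purity, the eigenvalues on $H^i(B)$ are therefore $\pm p^{i/2}$, with $i$ even, when $i<m$. By duality the same holds when $i>m$. The trace formula now shows that the trace on $H^m(B)$ is prime to $p$. □

### 2.2 Construction

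We define polynomials in $n$ affine variables, which include the coordinates of $H$. With each we associate a form $S$ of degree $\ell$ whose coefficients are functions on $H$.

DEFINITION 4. Let $n=2m+1+e$ with $e\in\{0,1\}$. Take variables $y_1,\dots,y_m$, and a variable $w$ if $e=1$. Put $y_{m+1}=\lambda$ and
$$g:=(y_1-t_0t_{m+1})^\ell+\sum_{j=1}^mt_j(y_{j+1}-t_jy_j)^\ell+e\,t_1t_2w^\ell .$$
The associated form is
$$S:=\eta_0^\ell+\sum_{j=1}^mt_j\eta_j^\ell+e\,t_1t_2w^\ell .$$

This $g$ has degree $2\ell+1$. To reach degree four, we introduce variables which stand for monomials, and multiply pairs of quadratic relations among them. Such products, studied through their weighted leading terms, are also the source of the quartics in [BBPZ26, Section 4].

Let $p\neq2$ and $m\geqslant8$, and put $x_j=t_j-c_j$. The table lists a set $\mathcal M$ of $2m+3$ formal monomials $M$ in $x_0,\dots,x_{m+1}$. Each comes with two relations $\alpha M=\beta\gamma$ and $\alpha'M=\beta'\gamma'$. In row 2 we take $3\leqslant j\leqslant m$, and in row 9 we take $4\leqslant j\leqslant m$.

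| row | $M$ | $\alpha$ | $\beta$ | $\gamma$ | $\alpha'$ | $\beta'$ | $\gamma'$ |
|---|---|---|---|---|---|---|---|
| 1 | $x_1x_2$ | $1$ | $x_2$ | $x_1$ | $1$ | $x_2$ | $x_1$ |
| 2 | $x_{j-1}x_j$ | $1$ | $x_j$ | $x_{j-1}$ | $x_{j-2}$ | $x_j$ | $x_{j-2}x_{j-1}$ |
| 3 | $x_0x_{m-1}$ | $x_m$ | $x_0$ | $x_{m-1}x_m$ | $x_{m-2}$ | $x_0$ | $x_{m-2}x_{m-1}$ |
| 4 | $x_1x_{m-1}$ | $x_m$ | $x_1$ | $x_{m-1}x_m$ | $x_2$ | $x_{m-1}$ | $x_1x_2$ |
| 5 | $x_2x_{m-1}$ | $x_m$ | $x_2$ | $x_{m-1}x_m$ | $x_1$ | $x_{m-1}$ | $x_1x_2$ |
| 6 | $x_2x_{m+1}$ | $x_3$ | $x_{m+1}$ | $x_2x_3$ | $x_{m-1}$ | $x_{m+1}$ | $x_2x_{m-1}$ |
| 7 | $x_1x_2x_{m-1}$ | $1$ | $x_{m-1}$ | $x_1x_2$ | $x_m$ | $x_{m-1}x_m$ | $x_1x_2$ |
| 8 | $x_1x_2x_3$ | $x_{m-1}$ | $x_3$ | $x_1x_2x_{m-1}$ | $x_4$ | $x_3x_4$ | $x_1x_2$ |
| 9 | $x_{j-2}x_{j-1}x_j$ | $x_{j-3}$ | $x_j$ | $x_{j-3}x_{j-2}x_{j-1}$ | $x_{j-1}$ | $x_{j-1}x_j$ | $x_{j-2}x_{j-1}$ |
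| 10 | $x_{m-1}x_mx_{m+1}$ | $x_{m-2}$ | $x_{m+1}$ | $x_{m-2}x_{m-1}x_m$ | $x_2$ | $x_2x_{m+1}$ | $x_{m-1}x_m$ |

The entries $\alpha,\beta,\alpha'$ have degree at most one, and every entry of degree at least two belongs to $\mathcal M$. Take a variable $z_M$ for each $M\in\mathcal M$, and put $z_M=M$ when $\deg M\leqslant1$. Let
$$a_0=x_{m-1},\qquad a_1=x_2x_{m-1},\qquad a_2=x_1x_{m-1},\qquad a_j=x_{j-2}x_{j-1}\quad(3\leqslant j\leqslant m+1),$$
and let $b_i=x_ix_{i+1}x_{i+2}$ for $1\leqslant i\leqslant 4$. Then $z_{a_j}$, $z_{a_jx_j}$ and $z_{b_i}$ are all defined.

DEFINITION 5. Let $n=4m+6+e$ with $1\leqslant e\leqslant4$, and let $\nu\in\{0,\lambda\}$. Take variables $y_0,\dots,y_{m+1},w_1,\dots,w_e$. Put $y_{m+2}=\nu y_0$ and
$$g_\nu:=\sum_{M\in\mathcal M}(\alpha z_M-\beta z_\gamma)(\alpha'z_M-z_{\beta'}z_{\gamma'})+\sum_{j=0}^{m+1}(y_{j+1}-t_jy_j)\big(z_{a_j}(y_{j+1}-c_jy_j)-z_{a_jx_j}y_j\big)+\sum_{i=1}^ez_{b_i}w_i^2 .$$
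The associated form is
$$S:=\sum_{M\in\mathcal M}(\alpha u_M-\beta u_\gamma)(\alpha'u_M-\gamma'u_{\beta'}-\beta'u_{\gamma'})+\sum_{j=0}^{m+1}a_j\eta_j^2+\sum_{i=1}^eb_iw_i^2,$$
where $u_M=0$ if $\deg M\leqslant1$. It does not depend on $\nu$.

### 2.3 Cutting and pasting

For a subvariety $Y\subseteq H$, let $C_Y(S)$ be the family of affine cones $\{S=0\}$ over $Y$.

PROPOSITION 6.

(i) *Let $h$ be the homogenization of $g$ in any degree $d\geqslant2\ell+1$. Then $[V(h)]\equiv1+[C_Z(S)]$.*

(ii) *Let $h_\nu$ be the homogenization of $g_\nu$ in degree $4$. Then $[V(h_\nu)]\equiv1+[C_H(S)]-[C_{Z_\nu}(S)]$.*

*Proof.* The top-degree part of $g$ does not involve $t_0$, and that of $g_\nu$ does not involve $w_1$. So the part at infinity of each hypersurface is a cone or a whole hyperplane, and has class $\equiv1$. It remains to compute the affine parts.

(i) Put $\eta_0=y_1-t_0t_{m+1}$ and $\eta_j=y_{j+1}-t_jy_j$ for $j\geqslant1$, so that $g=S$. Over $H$, this identifies the space of the $y_j$ with the affine hyperplane
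$$\Lambda(\eta):=\sum_{j=0}^mt_{j+1}\cdots t_m\,\eta_j=\lambda-t_0\cdots t_{m+1}.$$
Let $Q\to H$ be the family of projective hypersurfaces $S=0$, and let $Q'=Q\cap\{\Lambda=0\}$. Over $H\setminus Z$, the variety $\{g=0\}$ is isomorphic to $Q\setminus Q'$. Over $Z$ it is the family of affine cones over $Q'$. Therefore
$$[g=0]=[Q\setminus Q']-[Q_Z]+[Q'_Z]+[Z]+(\mathbb L-1)[Q'_Z]\equiv[Q\setminus Q']+[Z]-[Q_Z].$$
Neither $S$ nor $\Lambda$ involves $t_0$, so $[Q\setminus Q']\equiv0$. Finally, $[C_Z(S)]=[Z]+(\mathbb L-1)[Q_Z]$.

(ii) Substitute $z_M=M+u_M$. Then $g_\nu=G_2+G_3$, where $G_i$ is homogeneous of degree $i$ in $(u,y,w)$. Moreover $G_2=S(u,\eta,w)$ with $\eta_j=y_{j+1}-t_jy_j$.

Let $P\to H$ be the projective bundle with coordinates $(u,y,w)$, and let $Q_i=\{G_i=0\}\subseteq P$. Remove the zero section from $\{g_\nu=0\}$ and project to $P$. This map is an isomorphism over $P\setminus(Q_2\cup Q_3)$ and a $\mathbb G_m$-torsor over $Q_2\cap Q_3$. Its other fibers are empty. Hence
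$$[g_\nu=0]=[H]+[P]-[Q_2]-[Q_3]+\mathbb L[Q_2\cap Q_3]\equiv[G_2=0]+[G_3=0].$$

The variable $u_{x_0x_{m-1}}$ occurs in $G_3$ only in the term $-\eta_0y_0u_{x_0x_{m-1}}$. Where $\eta_0y_0=0$, this variable is free on $\{G_3=0\}$. Where $\eta_0y_0\neq0$, we can solve for it, and then $w_1$ is free. Thus $[G_3=0]\equiv0$.

The linear map $y\mapsto\eta$ has determinant $\pm(\nu-t_0\cdots t_{m+1})$. So $\{G_2=0\}$ and $C_H(S)$ are isomorphic over $H\setminus Z_\nu$. Over $Z_\nu$, the polynomial $G_2$ is invariant under translation of $y$ along $(1,t_0,t_0t_1,\dots)$, and that part has class $\equiv0$. □

### 2.4 The index

PROPOSITION 7. *In both constructions, $S$ has no nontrivial zero over any finite extension of $k(Z)$ of degree prime to $\ell$.*

*Proof.* It suffices to find a valuation $v$ of $k(Z)$ with value group $\Gamma\simeq\mathbb Z^m$, and coordinates in which $S=\sum\chi_i\epsilon_i^\ell+S'$, such that

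1. the $v(\chi_i)$ are distinct modulo $\ell\Gamma$, and
2. every term $c\,\epsilon_{i_1}\cdots\epsilon_{i_\ell}$ of $S'$ satisfies $\ell\,v(c)>v(\chi_{i_1})+\dots+v(\chi_{i_\ell})$.

Indeed, on an extension of degree prime to $\ell$, some extension of $v$ has ramification index prime to $\ell$. At a nonzero vector, the nonzero terms $\chi_i\epsilon_i^\ell$ then have distinct values. Every term of $S'$ has value larger than their minimum, so $S$ does not vanish.

For Definition 4, give $t_1,\dots,t_m$ negative real values which are linearly independent over $\mathbb Q$. The polynomial (1) splits over the completion of $k(t_1,\dots,t_m)$. So this valuation extends to $k(Z)$ with the same value group. The values of $1,t_1,\dots,t_m,t_1t_2$ are distinct modulo $\ell\Gamma$, as required.

For Definition 5, let $\mathfrak m$ be the maximal ideal of the point $(c_j)\in Z$. The equations of $Z$ give $\sum x_j=0$ and
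$$(c_m^{-1}-1)x_m+(c_{m+1}^{-1}-1)x_{m+1}\in\mathfrak m^2 .$$
Hence the point is smooth, with local parameters $x_1,\dots,x_m$. Choose $\mathbb Q$-linearly independent real numbers $\theta_1<\dots<\theta_m$ within $0.001$ of
$$0.99,\ 1,\ 1,\ \dots,\ 1,\ 1.01$$
respectively. Let $v$ be the monomial valuation with $v(x_j)=\theta_j$ for $1\leqslant j\leqslant m$. Then $v(x_0)\geqslant\theta_1$ and $v(x_{m+1})\geqslant\theta_m$.

Let $\overline M$ be obtained from $M$ by replacing $x_0$ with $x_1$ and $x_{m+1}$ with $x_m$. Put $u_M=\overline M\epsilon_M$ and $\chi_M=\alpha\alpha'\overline M^2$. The summand of $S$ indexed by $M$ becomes
$$\chi_M(\epsilon_M-*\,\epsilon_\gamma)(\epsilon_M-*\,\epsilon_{\beta'}-*\,\epsilon_{\gamma'}),$$
where each $*$ has nonnegative value. So condition 2 follows if $v(\chi_M)>v(\chi_{M'})$ for every $M'\in\mathcal M$ among $\gamma,\beta',\gamma'$.

The degree of $\chi_M$ is $4$ in row 1, $5$ in row 2, $6$ in rows 3–6, $7$ in row 7, and $8$ in rows 8–10. This settles the comparisons between different degrees. Within rows 2 and 9, the value increases with $j$. Three comparisons remain.

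- Row 6 against row 5: the difference is $\theta_3+\theta_m-\theta_1-\theta_{m-1}>0$.
- Row 9 with $j=4$ against row 8: it is $\theta_3+\theta_4-\theta_1-\theta_{m-1}>0$.
- Row 10 against row 9 with $j=m$: it is $\theta_2+2\theta_m-\theta_{m-3}-\theta_{m-2}-\theta_{m-1}>0$.

Condition 1 says that the squarefree monomials $\alpha\alpha'$, $a_j$, $b_i$ are distinct. Row 1 gives $1$. Row 2, $a_0$ and row 7 give $x_1,\dots,x_m$. The $a_j$ with $j\geqslant3$ give the $x_ix_{i+1}$. Rows 9 and 3 give the $x_ix_{i+2}$. Rows 4, 5, 6, 8, 10 and $a_1,a_2$ give
$$x_2x_m,\quad x_1x_m,\quad x_3x_{m-1},\quad x_4x_{m-1},\quad x_2x_{m-2},\quad x_2x_{m-1},\quad x_1x_{m-1}.$$
In each of these the indices differ by at least three, since $m\geqslant8$. The $b_i$ are cubic. □

## 3. The measure $\mu$

### 3.1 An invariant of fields

Write $E^{\mathrm{pf}}$ for the perfect closure of a field $E$, and put $K=k(B)^{\mathrm{pf}}$. A field-valued point of $B$ is *dominant* if it lies over the generic point. A dominant $f\in B(K)$ is defined over some finite purely inseparable extension $K_1$ of $k(B)$. We set
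$$\deg f:=\frac{[K_1:f^*k(B)]}{[K_1:k(B)]}\in\mathbb Z_{(\ell)} .$$
For the other points of $B(K)$ we set $\deg f=0$.

DEFINITION 8. Let $\kappa$ be a perfect extension of $k$. Let $A(\kappa)$ be the $\mathbb F_\ell$-vector space with basis $B(\kappa)$, modulo the non-dominant points.

A *null relation* consists of a projective variety $Y$, finitely many morphisms $f_i:Y\to B$, and coefficients $n_i\in\mathbb F_\ell$, such that
$$\sum n_i\deg f_i(y)=0\ \text{ in }\mathbb F_\ell\quad\text{for all }y\in Y(K).$$
Let $N(\kappa)\subseteq A(\kappa)$ be the span of the elements $\sum n_if_i(y)$, for all null relations and all $y\in Y(\kappa)$. Put $F(\kappa):=A(\kappa)/N(\kappa)$.

The degree is a linear form on $F(K)$ with value $1$ on the generic point. Hence $F(K)\neq0$. A field extension induces injections on $A$ and on $N$.

LEMMA 9.

(i) *If $\kappa'$ is the perfect closure of a purely transcendental extension of $\kappa$, then $A(\kappa')=A(\kappa)$ and $N(\kappa')=N(\kappa)$.*

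(ii) *If an extension $\kappa'$ has a $\kappa$-place to $\kappa$, then $N(\kappa')\cap A(\kappa)=N(\kappa)$.*

(iii) *If $\kappa$ is the perfect closure of a finitely generated extension of $k$, then $F(\kappa)$ is finite dimensional.*

*Proof.* For (ii), the place specializes points of projective varieties. This gives a retraction $A(\kappa')\to A(\kappa)$ which carries $N(\kappa')$ into $N(\kappa)$.

For a smooth projective $W$, define $H^m_{\mathrm{tr}}(W)$ as follows. If $p=0$, it is $H^{m,0}\oplus H^{0,m}$. If $p>0$, descend $W$ to some $\mathbb F_q$. Take the sum of the generalized Frobenius eigenspaces in $H^m(W,\overline{\mathbb Q}_\ell)$ whose eigenvalues are not divisible by $q$. These subspaces are preserved by pullback, and by pushforward between varieties of equal dimension.

They also inject into the cohomology of any dense open subset. Indeed, classes supported in positive codimension have Hodge coniveau at least one if $p=0$. If $p>0$, their Frobenius eigenvalues are divisible by $q$, by purity and integrality (compare [Esn03]).

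By Proposition 3, $H^m_{\mathrm{tr}}(B)\neq0$. Cup product is nondegenerate on this space. For $p>0$ this holds because an eigenvalue $a$ and its dual $q^m/a=\overline a$ are Galois conjugate. Choose $\omega,\omega'\in H^m_{\mathrm{tr}}(B)$ with $\int_B\omega\omega'=1$.

We claim that $B$ is not uniruled. Otherwise there is a dominant morphism $Y\times\mathbb A^1\to B$ with $Y$ smooth and affine of dimension $m-1$. Since $H^m(Y\times\mathbb A^1)=0$, the pullback of $\omega$ to some smooth projective alteration of $B$ vanishes on a dense open subset. It therefore vanishes, which is absurd. It follows that a dominant point of $B$ over $\kappa(T)^{\mathrm{pf}}$ is defined over $\kappa$. Together with (ii), this proves (i).

For (iii), use [dJ96] to choose a connected smooth projective $W$ with $\kappa\subseteq k(W)^{\mathrm{pf}}$. We show that any $r>\dim H^{2m}(W)$ points $f_1,\dots,f_r\in B(\kappa)$ are linearly dependent in $F(\kappa)$.

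Choose a smooth projective alteration $\pi:W'\to W$ on which all the $f_i$ become morphisms. Put $\omega_i=\pi_*f_i^*\omega/\deg\pi$. Cohomology is unchanged by purely inseparable covers, so $f_i^*\omega$ is a pullback from $W$ over some dense open subset. Thus $\pi^*\omega_i$ and $f_i^*\omega$ agree on a dense open subset of $W'$. Both lie in $H^m_{\mathrm{tr}}(W')$, so they are equal. Define $\omega_i'$ in the same way.

Let $Y\subseteq B^r$ be the image of $W'$, and write $f_i$ also for its projections. A point $y\in Y(K)$ lifts to a morphism $\varphi:B'\to W'$ from a smooth projective alteration $B'$ of $B$. We have
$$\deg(B'/B)\cdot\deg f_i(y)=\int_{B'}\varphi^*\pi^*(\omega_i\omega_i').$$
The classes $\omega_i\omega_i'$ are linearly dependent. So the functions $y\mapsto\deg f_i(y)$ are linearly dependent, and hence are dependent over $\mathbb Q$. Reducing a primitive integral relation modulo $\ell$ gives a null relation on $Y$ with some $n_i\neq0$. Evaluate it at $(f_1,\dots,f_r)\in Y(\kappa)$. □

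### 3.2 Alterations

DEFINITION 10. A *good triple* $(W,D,G)$ consists of a smooth projective variety $W$, possibly disconnected, a simple normal crossing divisor $D$, and a finite group $G$ acting on $(W,D)$. We require that $G$ act freely on $W^\circ:=W\setminus D$, and that distinct components of $D$ in one orbit be disjoint.

The next lemma follows de Jong's induction [dJ96], keeping track of freeness.

LEMMA 11. *Let $X$ be an integral variety and $X'\to X$ a torsor under a finite group $G$. There are a good triple $(W,D,G\times G')$ and a $G$-equivariant, $G'$-invariant morphism $W^\circ\to X'$ such that the induced map from $W^\circ/(G\times G')$ is a finite universal homeomorphism onto a dense open subset of $X$.*

*Proof.* We use induction on $\dim X$, the case of a point being trivial. We may shrink $X$. Choose a dominant morphism $X\to X_1$ to an integral variety of dimension $\dim X-1$. Arrange that the reduced geometric generic fiber of $X'\to X_1$ is a smooth curve with at least three punctures on each component.

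Choose a finite normal extension $E$ of $k(X_1)$ over which the components, their smooth compactifications, the punctures, and the $\ell^2$-torsion points of the Jacobians are defined. Let $G_1=\mathrm{Aut}(E/k(X_1))$, and let $X_1'$ be the normalization of $X_1$ in $E$. After shrinking $X_1$, we may assume the following.

- $G_1$ acts freely on $X_1'$, and $X_1'/G_1\to X_1$ is a finite universal homeomorphism.
- $(X'\times_{X_1}X_1')_{\mathrm{red}}$ is the complement of disjoint sections in a disjoint union of smooth proper curves over $X_1'$.

Apply the induction hypothesis to $X_1'\to X_1'/G_1$, and call the resulting triple $(W_1,D_1,G')$. Put $W^\circ=(X'\times_{X_1}W_1^\circ)_{\mathrm{red}}$. The group $G\times G'$ acts freely on it. The quotient is $(X\times_{X_1}(W_1^\circ/G'))_{\mathrm{red}}$, which maps to $X$ as required.

It remains to compactify $W^\circ$. Because of the level structure, the pointed curves over $W_1^\circ$ have stable reduction at the generic points of $D_1$ [DM69]. A smooth pointed curve over the complement of a normal crossing divisor in a regular scheme extends to a stable curve over the whole scheme if it does so at the generic points of the divisor [dJO97, Moc99]. So our curves extend over $W_1$. The group action extends by uniqueness of stable models.

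The total space is a projective toroidal embedding with interior $W^\circ$. Its functorial toroidal resolution [IT14, Section 3] is equivariant and does not change the interior. Blowing up the boundary strata in order of increasing dimension then gives a good triple. □

### 3.3 Sheaves on Berkovich spaces

Give $k$ the trivial absolute value. A point $x$ of the Berkovich space $X^{\mathrm{an}}$ of a variety $X$ is a scheme point $\xi\in X$ together with an absolute value on $k(\xi)$ which is trivial on $k$. The space is locally compact and Hausdorff [Ber90]. Let $\kappa(x)$ be the perfect closure of the residue field of this absolute value.

For a projective variety $Y\subseteq\mathbb P^a$, define a sheaf of sets $\underline Y$ on $X^{\mathrm{an}}$. Its sections are the assignments $x\mapsto y(x)\in Y(\kappa(x))$ which are locally the reduction of $(\phi_0:\dots:\phi_a)$. Here the $\phi_i$ have no common zero, and belong to the perfection of the coordinate ring of an affine open subset of $X$.

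The condition that a reduction lie in a given closed subvariety is expressed by strict inequalities, so it is open. The same holds for pairs of reductions. Hence the stalk of $\underline Y$ at $x$ is $Y(\kappa(x))$, and $\underline Y$ is functorial in $Y$.

Let $\mathcal A$ be the sheaf of $\mathbb F_\ell$-vector spaces freely generated by $\underline B$, modulo the $\underline Y$ for closed $Y\subsetneq B$. Let $\mathcal N\subseteq\mathcal A$ be generated by the images of the null relations, and put $\mathcal F=\mathcal A/\mathcal N$. The stalks of these sheaves are $A(\kappa(x))$, $N(\kappa(x))$ and $F(\kappa(x))$. Their formation commutes with restriction to subvarieties. Finite universal homeomorphisms change neither the space nor the sheaves.

Fix a good triple $(W,D,G)$ and put $U=W^\circ/G$. The *strata* are the components of the intersections of components of $D$, including the components of $W$. For the generic point $\xi$ of a stratum, write $c(\xi)$ for its codimension and $G_\xi$ for its stabilizer. Put $\kappa_\xi=(k(\xi)^{\mathrm{pf}})^{G_\xi}$.

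PROPOSITION 12. *The space $H^*_c(U^{\mathrm{an}},\mathcal F)$ is finite dimensional, with Euler characteristic*
$$\sum_{\xi\bmod G}(-1)^{c(\xi)}\dim F(\kappa_\xi).$$

We first recall Thuillier's retraction [Thu07, Section 3]. Represent $x\in(W^\circ)^{\mathrm{an}}$ by a point $P\in W^\circ(\Omega)$, where $\Omega$ is a complete valued field with valuation ring $O$. On an affine neighborhood of the center of $x$ in $W$, choose étale coordinates $s_i$ such that $D=\{\prod s_i=0\}$. Put $T_i=s_i/s_i(P)-1$. A regular function on this neighborhood has an expansion $\phi=\sum\phi_IT^I\in O[[T]]$. For $0\leqslant r\leqslant1$, define a point $x(r)$ by
$$|\phi|_{x(r)}=\sup_I|\phi_I|\,r^{|I|}.$$
The subring $O[[T]]$ of the completed local ring of $W_\Omega$ at $P$ does not depend on the coordinates, and neither do these Gauss seminorms. In particular, the construction is $G$-equivariant.

The map $(x,r)\mapsto x(r)$ is continuous and proper, and $x(r)(r')=x(\max(r,r'))$. It is a strong deformation retraction onto the set of valuations which are monomial in the equations of $D$. This set is the disjoint union of open cones $\mathbb R_{>0}^{c(\xi)}$, one for each $\xi$. The retraction descends to $U^{\mathrm{an}}=(W^\circ)^{\mathrm{an}}/G$. Let $\Sigma\subseteq U^{\mathrm{an}}$ be the image of the cones.

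LEMMA 13. *Let $x\in U^{\mathrm{an}}$ and $0<b\leqslant1$. The pullback of $\mathcal F$ to $[0,b)$ along $r\mapsto x(r)$ has zero cohomology with compact support.*

*Proof.* It suffices to prove this for the pullback $\mathcal G$ of $\mathcal A$ or of $\mathcal N$ to $[0,1)$. We first show:

$(*)$ *$\mathcal G$ embeds in the constant sheaf with value $\mathcal G_0$, by a map which is the identity at $0$.*

Represent $x$ by $P\in U(\Omega)$, where $\Omega$ is maximally complete, with divisible value group and with residue field $\kappa(x)$. To obtain $\Omega$, enlarge the value group without changing the residue field, take the perfect closure, and then take a maximal immediate extension. Such a field is henselian and defectless [War89, Section 31]. All its finite extensions are therefore unramified.

Lift $P$ to $W^\circ(\Omega')$, with $\Omega'/\Omega$ finite Galois. Since $W^\circ\to U$ is étale, the ring $R'=O'[[T]]$ attached to the lift is a subring of the completed local ring of $U_{\Omega'}$ at $P$. By $G$-equivariance it does not depend on the lift. So it is stable under $\mathrm{Gal}(\Omega'/\Omega)$.

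The extension $O'/O$ is étale. By Galois descent for the ideal $(T)$, we can replace the $T_i$ by invariant parameters $T_i'$ without changing the Gauss seminorms. The invariant subring is then $R=O[[T']]$. Functions on $U$ which are regular at $P$ lie in the localization of $R$ at $(T')$, and $x(r)$ is induced by the Gauss seminorm of radius $r$.

For $0<r<1$, the residue field of this norm is purely transcendental over $\kappa(x)$, because the value group of $\Omega$ is divisible. Lemma 9(i) thus gives injections $\mathcal G_r\to\mathcal G_0$.

These injections form a map of sheaves. To see this, suppose that a section $(\phi_i)$ of $\underline B$ is dominant at $x(r_0)$. Its image in $B(\kappa(x))$ is the reduction of a point $(\psi_i)$ with coordinates in $\Omega$. The inequalities
$$|\phi_i\psi_j-\phi_j\psi_i|_r<\max_a|\phi_a|_r\cdot\max_a|\psi_a|$$
hold at $r=r_0$, and hence nearby. So the image is locally constant. This proves $(*)$.

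Apply $(*)$ to $x(a)$. It shows that, for every $a<1$, the restriction of $\mathcal G$ to $[a,1)$ embeds in a constant sheaf, with equality of stalks at $a$. Hence every section on an interval $(a,a']$ extends uniquely to $[a,a']$, and then beyond $a$ if $a>0$. Thus every germ at $a'$ extends to $[0,a']$.

In other words, the subspaces $\mathcal G_r\subseteq\mathcal G_0$ decrease as $r$ increases. Intersecting with finite dimensional subspaces of $\mathcal G_0$ writes $\mathcal G|_{[0,b)}$ as a filtered union of finite direct sums of sheaves $(\mathbb F_\ell)_{[0,b')}$, extended by zero. A half-open interval has no cohomology with compact support, and this cohomology commutes with filtered unions. □

*Proof of Proposition 12.* Let $\mathcal F'$ be the extension by zero of $\mathcal F|_{U^{\mathrm{an}}\setminus\Sigma}$. Let $\rho:U^{\mathrm{an}}\times[0,1]\to U^{\mathrm{an}}$ be the retraction. For each $x$, the set of $r$ with $x(r)\notin\Sigma$ is empty or of the form $[0,b)$. By Lemma 13, $\rho^*\mathcal F'$ is acyclic on every fiber of the projection to $U^{\mathrm{an}}$. Proper base change gives $H_c^*(U^{\mathrm{an}}\times[0,1],\rho^*\mathcal F')=0$.

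The identity of $H^*_c(U^{\mathrm{an}},\mathcal F')$ factors through this group, by pullback along the proper map $\rho$ and restriction to $r=0$. Therefore
$$H_c^*(U^{\mathrm{an}},\mathcal F)=H^*_c(\Sigma,\mathcal F).$$

The group $G_\xi$ preserves each component of $D$ through $\xi$, so it fixes the cone of $\xi$ pointwise. Hence $\Sigma$ is a union of open cones indexed by the orbits of the $\xi$. By Lemma 9(iii), it is enough to show that $\mathcal F$ is constant with value $F(\kappa_\xi)$ on the cone of $\xi$.

Let $x'\in(W^\circ)^{\mathrm{an}}$ lie in this cone, with image $x$. Then $\kappa(x)=\kappa(x')^{G_\xi}$. Moreover $\kappa(x')$ is the perfect closure of a purely transcendental extension of $k(\xi)$. By Lemma 9(i), $A(\kappa(x))=A(\kappa_\xi)$.

Breaking ties lexicographically refines $x'$ to a $G_\xi$-invariant monomial valuation with residue field $k(\xi)$. This gives a $\kappa_\xi$-place from $\kappa(x)$ to $\kappa_\xi$. By Lemma 9(ii), $N(\kappa(x))=N(\kappa_\xi)$.

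Finally, $\kappa_\xi$ is the perfect closure of the residue field of $W/G$ at the image of $\xi$. Lifting coordinates to the perfection of that local ring, we see that every point of $B(\kappa_\xi)$ defines a section over the whole cone. □

PROPOSITION 14. *The formula*
$$\mu(X):=\sum_i(-1)^i\dim H_c^i(X^{\mathrm{an}},\mathcal F)$$
*defines a group homomorphism $K_0(\mathrm{Var}_k)/(\mathbb L)\to\mathbb Z$ with $\mu(1)=0$.*

*Proof.* By Lemma 11 and noetherian induction, every variety is partitioned into subvarieties which are, up to finite universal homeomorphisms, of the form $W^\circ/G$. Proposition 12 and the long exact sequence for compact supports give finiteness and additivity.

To compute $\mu((W^\circ/G)\times\mathbb A^1)$, use the triple $(W\times\mathbb P^1,\ D\times\mathbb P^1+W\times\{\infty\},\ G)$. Its strata come in pairs of opposite sign, with fields $\kappa_\xi(T)^{\mathrm{pf}}$ and $\kappa_\xi$. These cancel by Lemma 9(i). So $\mu$ vanishes on the ideal $(\mathbb L)$. Lastly, $\mu(1)=\dim F(k)=0$. □

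PROPOSITION 15. *Let $S$ be the form of Definition 4 or 5.*

(i) *Let $Y\subseteq H$ have dimension at most $m$, and suppose its components of dimension $m$ are rational. Then $\mu(C_Y(S))=0$.*

(ii) *$\mu(C_Z(S))=\dim F(K)>0$.*

*Proof.* Let $Y\subseteq H$ be integral of dimension at most $m$. We first compute $\mu(C_Y(S))$ after shrinking $Y$. We may assume that $S$ is diagonal, and that each coefficient is zero or a unit. If some coefficient is zero, then $\mu(C_Y(S))=0$. Otherwise $[C_Y(S)]\equiv[Y]-[Q]$, where $Q\to Y$ is the smooth projective family $S=0$.

Apply Lemma 11 to the torsor of $\ell$-th roots of the coefficients. After shrinking $Y$, we obtain a good triple $(W,D,G)$ which computes $\mu(Y)$. Let $Q_0$ be the Fermat hypersurface of degree $\ell$ in as many variables as $S$. Then $(W\times Q_0,D\times Q_0,G)$ is a good triple which computes $\mu(Q)$.

The variety $Q_0$ is a smooth quadric of positive dimension or a smooth cubic of dimension at least two. So it is unirational [Kol02]. The boundary strata of $W$ have dimension less than $m$. By Lemma 9(i), the boundary strata of both triples therefore contribute nothing to Proposition 12. Hence
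$$\mu(C_Y(S))=\dim F(k(Y)^{\mathrm{pf}})-\dim F(k(Q)^{\mathrm{pf}}).\tag{2}$$

Unirationality of $Q_0$ and Lemma 9(i) also show that a dominant point of $B$ over $k(Q)^{\mathrm{pf}}$ is algebraic over $k(Y)$. The generic fiber of $Q$ is geometrically integral, so
$$A(k(Q)^{\mathrm{pf}})=A(k(Y)^{\mathrm{pf}}).\tag{3}$$
This space vanishes if $\dim Y<m$ or if $Y$ is rational. Part (i) follows by noetherian induction.

For (ii), part (i) allows us to replace $Z$ by a dense open subset $Y$. By Proposition 7, no diagonal coefficient is zero. By (2), it remains to show that $F(k(Q)^{\mathrm{pf}})=0$.

Let $f$ be a dominant point of $B$ over $k(Q)^{\mathrm{pf}}$. By (3) it lies in $B(K)$. Embed $Q$ in $B\times\mathbb P^a$, and let $Y'\subseteq B\times\mathbb P^a\times B$ be the closure of the pair formed by the generic point of $Q$ and $f$. The image $\Delta$ of $Y'$ in $B\times B$ is integral of dimension $m$. It dominates both factors, and is generically purely inseparable over the first.

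We claim that the last projection $Y'\to B$, with coefficient $1$, is a null relation. Let $y\in Y'(K)$ have dominant last coordinate, and let $K_1\subseteq K$ be a finite extension of $k(B)$ over which $y$ is defined. Then $y$ lies over the generic point of $\Delta$, so it gives an embedding $k(\Delta)\subseteq K_1$. Through the first factor, $K_1$ becomes an extension of $k(Z)$ over which $S$ has a nontrivial zero. By Proposition 7, $\ell$ divides the degree of this extension. Since $\ell\neq p$, it divides $[K_1:k(\Delta)]$. So the last coordinate of $y$ has degree zero modulo $\ell$.

This proves the claim, and hence $f\in N(k(Q)^{\mathrm{pf}})$. □

### 3.4 Proof of Theorem 2

We first work over $k$. In cases (a) and (c) we have $n\geqslant d\geqslant2\ell+1$. Write $n=2m+1+e$ with $m\geqslant\ell$ and $e\in\{0,1\}$. Let $h$ be the homogenization of $g$ in degree $d$. Propositions 6(i), 14 and 15 give
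$$\mu(V(h))=\dim F(K)>0=\mu(1).$$

In case (b), write $n=4m+6+e$ with $m\geqslant8$ and $1\leqslant e\leqslant4$. The variety $Z_0$ is a union of hyperplanes in $H$. So Propositions 6(ii) and 15 give
$$\mu(V(h_0))-\mu(V(h_\lambda))=\mu(C_Z(S))-\mu(C_{Z_0}(S))>0 .$$
Let $h$ be one of $h_0,h_\lambda$ for which $\mu(V(h))\neq0$.

In every case, $[V(h)]\neq1\bmod\mathbb L$ over $k$. Suppose that $[V(h)]=1\bmod\mathbb L$ over some other field of characteristic $p$. This relation involves finitely many schemes, isomorphisms and closed immersions. It therefore spreads out to a subring which is finitely generated over the prime field. Such a ring has a homomorphism to $k$, and base change gives the same relation over $k$. This is a contradiction. □

*Remark* 16. The measure $\mu$ takes values in $\mathbb Z$ and is invariant under universal homeomorphisms. The same argument therefore proves properties (i) and (ii) of the introduction.

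*Remark* 17. For $d>2\ell+1$, the form $h$ above has a linear factor. To avoid this, replace one coefficient of $S$ in Definition 4 by $t_1^{d-2\ell}$: that of $\eta_0^\ell$ if $\ell\mid d$, and that of $\eta_1^\ell$ otherwise. Make the same change in $g$. The new $g$ has degree $d$, and its top-degree part omits $y_2$. The proofs of Propositions 6, 7 and 15 apply unchanged.

Both the old and the new $g$ are irreducible. Over $k(H)$ they define an open subset of a smooth projective hypersurface of positive dimension. As polynomials in $(y,w)$ they are primitive, because the coefficient of $y_1^{\ell-1}y_2$ is a nonzero scalar times a power of $t_1$, and $t_1$ does not divide the constant term.
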